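\documentclass[12pt]{article}
\usepackage[a4paper,margin=20mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\renewcommand{\thesection}{\Roman{section}}
\numberwithin{equation}{section}
\newtheorem{Th}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{Prop}{Proposition}
\newtheorem{Co}{Corollary}
\newtheorem{Dfi}{Definition}
\newtheorem{Rm}{Remark}
\newtheorem{oq}{Open problem}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\M}{\mathbf M}
\newcommand{\ep}{\varepsilon}
\newcommand{\ex}{\mathfrak e}
\newcommand{\res}{\mathbin{\llcorner}}
\newcommand{\df}{\operatorname{def}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{Lagrangian cones minimizing area in every genus\\ and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\bf Abstract: }{\it We prove that the Schoen--Wolfson cone of type $(q+1,q)$ has least area among all oriented Lagrangian surfaces with the same boundary, and more generally among Lagrangian integral currents, for $q=1$ and for all sufficiently large $q$. Minimality was previously known only among discs. This decides, for competitors of arbitrary genus, the conjecture of Schoen and Wolfson that the $(2,1)$ cone is the only minimizing one: it is minimizing, and so are infinitely many others. We give applications to Legendrian currents in the Heisenberg group and to area-preserving maps of the disc.}
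\medskip

\noindent{\bf Math. Class.} 53D12, 49Q05, 49Q15, 58E20

\section{Introduction}
\subsection{Lagrangian cones and vortices of the Lagrangian angle}
Let $(z,w)$ be coordinates on $\C^2$ and set
\[
J_z=\tfrac i2\,dz\wedge d\bar z,\qquad J_w=\tfrac i2\,dw\wedge d\bar w,\qquad \omega=J_w-J_z,\qquad \Omega=i\,dw\wedge d\bar z .
\]
Thus $\omega$ is the standard symplectic form for the complex coordinates $(w,\bar z)$. An oriented surface is \emph{Lagrangian} if $\omega$ vanishes on it. On such a surface $\Omega=g\,d\mathrm{vol}$ for an $S^1$-valued map $g$, the \emph{Lagrangian angle}. The area is critical under Hamiltonian variations exactly when $g$ is harmonic.

Schoen and Wolfson \cite{SW} minimized area among Lagrangian maps from a fixed surface. They proved that minimizers are branched immersions away from finitely many points, at which $g$ has a vortex. Such points can be unavoidable, even in a K3 surface \cite{Wo}. The tangent cone at a vortex is stable, and up to congruence and orientation the stable non-flat cones are
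\begin{equation}\label{cone}
C_q=\Big\{\tfrac{r}{\sqrt{p+q}}\big(\sqrt p\,e^{iq\theta},\sqrt q\,e^{ip\theta}\big)\ :\ r\ge0,\ \theta\in\R/2\pi\mathbb Z\Big\},\qquad q\ge1,\quad p=q+1 .
\end{equation}
We orient $C_q$ by $dr\wedge d\theta$. Its Lagrangian angle is $e^{i\theta}$ and its density is $\mu=\sqrt{pq}$.

Schoen and Wolfson conjectured that $C_1$ is the only one of these cones which minimizes area; see \cite{LW}, where evidence from mean curvature flow is given. The question depends on the class of competitors. Gaia, Li and Orriols \cite{GLO} recently proved that every $C_q$ minimizes among Lagrangian \emph{discs}. They point out that their method does not settle the case of higher genus, and that the blow-up of a minimizing map gives no information about it. This is the case that matters when area is minimized in a homology class, as in \cite{Or}. To our knowledge no $C_q$ was known to be minimizing in this sense. It is the subject of this paper.

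\begin{Dfi}
An integer rectifiable $2$-current is \textbf{Lagrangian} if $\omega$ vanishes on almost all of its tangent planes. The cone $C_q$ is \textbf{minimizing} if $\M(T_0)\ge\M(C_q\res B_1)=\pi\mu$ for every compactly supported Lagrangian integral current $T_0$ with $\partial T_0=\partial(C_q\res B_1)$.\hfill$\Box$
\end{Dfi}

The competitors include all Lipschitz Lagrangian maps from compact oriented surfaces of any genus that span the link with degree one. They need not be exact.

\begin{Th}\label{main}
\begin{enumerate}
\item[a)] The cone $C_1$ is minimizing.
\item[b)] There is $q_0$ such that $C_q$ is minimizing for every $q\ge q_0$.\hfill$\Box$
\end{enumerate}
\end{Th}

Part a) follows from a sharp inequality in which the boundary is not prescribed. We write $D^2$ for the open unit disc of the $z$-plane.

\begin{Th}\label{free}
Let $T$ be a Lagrangian integer rectifiable current in $D^2\times\C$, with finite mass, bounded support and no boundary in $D^2\times\C$. If $z_\#T=[\![D^2]\!]$ and $T(\Omega)=0$, then
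\[
\M(T)\ge\frac{3\pi}{\sqrt2}.
\]
Equality holds for $T=C_1\res(D^2\times\C)$.\hfill$\Box$
\end{Th}

\begin{Rm}\label{nocal}
No $C_q$ minimizes among non-orientable surfaces, and all multiple covers of $C_q$ are unstable \cite[Section 7]{SW}. In particular no calibration proves Theorem \ref{main}: a proof has to use that the vortex has degree one.\hfill$\Box$
\end{Rm}

Gaia and Rivi\`ere \cite{GR} attach to an $S^1$-valued map $g$ the potential $a$ of the Hodge decomposition $-ig^{-1}dg=*da+db$. The lift $e^ag$ is meromorphic when $g$ is harmonic, and the vortices are controlled by a degree count on the level sets of $a$, followed by the coarea formula. On $C_q$ one finds
\[
a=\mu^{-1}\log r,\qquad e^ag=r^{1/\mu}e^{i\theta},
\]
and $a$ is the Lagrange multiplier of the constraint $\omega=0$. On the disc $a$ is a Green function. The resulting functional was introduced in \cite{GOR} and is the main tool of \cite{GLO}.

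For a competitor of unknown topology we work in the ambient space, with the distance to a centre which depends on the competitor and on the scale. For $q=1$ we slice by the level sets of this function. Each slice can be spliced into a single loop, whatever the genus, and we estimate the loop by Hurwitz's Fourier method \cite{Hu}. One mode has the wrong sign, and the motion of the centre compensates for it. For large $q$ we build a closed form, containing the term $a\,\omega$, which calibrates $C_q$ across an annulus whose radii have ratio $e^{cq}$, in the spirit of Lawlor's criterion \cite{La}. A competitor with less area must then stay exponentially close to a translate of the cone, and an induction on scales shows that it gains nothing.

Our arguments do not cover the finitely many values $2\le q<q_0$, and we have not computed $q_0$.

\begin{oq}
Can one take $q_0=2$ in Theorem \ref{main}?
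\end{oq}

Section II fixes the notation. Section III contains the proofs of Theorem \ref{free} and Theorem \ref{main} a). Section IV, which is independent of Section III, contains the proof of Theorem \ref{main} b). Two applications are given in Section V, and two auxiliary lemmas in the Appendix.

\section{Notation and preliminary results}
\subsection{Notation}
We follow \cite{Fe} for currents. We write $\|T\|$ for the mass measure of $T$, $\tau$ for its unit tangent $2$-vector and $\nabla^T$ for the tangential gradient. In pointwise formulas $2$-forms are evaluated on $\tau$ unless we say otherwise. Let $\Omega'=i\,dw\wedge dz$. The self-dual and anti-self-dual parts of a simple $2$-vector have equal norms, so $\omega^2+|\Omega|^2=(J_z+J_w)^2+|\Omega'|^2=1$. On Lagrangian planes this becomes
\begin{equation}\label{pl}
|\Omega|^2=4J_z^2+|\Omega'|^2=1 .
\end{equation}

\subsection{The deficit}
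By a \emph{competitor} we now mean a Lagrangian locally integral cycle $T$ in $\C^2$ which coincides with a translate $C'$ of $C_q$ outside a compact set. Its \emph{deficit} is
\[
\df(T)=\M(C'\res B_\rho)-\M(T\res B_\rho),\qquad\rho\text{ large}.
\]
It is invariant under translations and quadratic under dilations. Since $T-C'$ is a compactly supported cycle, $z_\#T=q[\![\C]\!]$. If $T_0$ is as in Definition 1, then $T=T_0+C_q\res(\C^2\setminus B_1)$ is a competitor with $\df(T)\ge\pi\mu-\M(T_0)$. So it suffices to show that no competitor has positive deficit.

\subsection{Sums over fibres}
We use the following standard estimate; compare \cite{JS,DS}.

\begin{lem}\label{BV}
Let $T$ be a locally integral $2$-cycle in a Riemannian manifold and $f$ a smooth function. Let $\pi$ be a smooth map from a neighbourhood of $\operatorname{spt}f$ to an oriented flat surface, proper on $\operatorname{spt}f$, with $|d\pi|\le L$. Then $\pi_\#(T\res f)$ is given by the function $[f]$ obtained by summing $f$ over the fibres, with signs and multiplicities, and
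\[
|D[f]|(E)\le L\int_{\pi^{-1}(E)}|\nabla^Tf|\,d\|T\| .
\]
\end{lem}
\begin{proof}
Use the area formula and $\partial\pi_\#(T\res f)=-\pi_\#(T\res df)$.
\end{proof}

\section{Proof of Theorem \ref{free} and Theorem \ref{main} a)}
In this section $A=3/\sqrt2=2.12132\ldots$

\subsection{Two inequalities for loops}
Averages and $L^2$ norms refer to $d\theta/2\pi$ on $\R/2\pi\mathbb Z$, and subscripts denote Fourier coefficients.

\begin{Dfi}
An \textbf{admissible loop} consists of a real function $\chi$ and complex functions $w,h$ such that $\chi(\theta)-\theta$ and $w$ are periodic and Lipschitz, $h$ is periodic and measurable, $|h|$ is a constant $L$, and $u=-iw'$ satisfies
\begin{equation}\label{adm}
\Re(u\bar h)=|u|^2+\chi'^2\quad\text{a.e.},\qquad \fint\Re(u\bar w)=1 .
\end{equation}
With $\zeta=e^{i\chi}$ we set
\[
X=\fint u\bar\zeta,\qquad m=\frac12\fint u\bar\zeta^2,\qquad I(\lambda,v)=\fint(1+v\cos\chi)\big(|h|+\lambda\Re(\bar\zeta h)\big).
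\]
\end{Dfi}

The cone $C_1$ will correspond to $\chi=\theta$, $u=\sqrt2e^{2i\theta}$, $h=Ae^{2i\theta}$.

\begin{lem}\label{loop}
Every admissible loop satisfies the following.
\begin{enumerate}
\item[a)] If $0\le\lambda\le1$ and $|X|\le2$, then
\[
I(\lambda,0)\ge\sqrt{1-\lambda^2}\sqrt{\tfrac92-|X|^2}+\tfrac32\lambda\Re X .
\]
\item[b)] If $0\le\lambda\le\frac19$ and $|X|\le\frac18$, then
\[
I(\lambda,\tfrac32\lambda)\ge A+\tfrac1{10}\lambda^2+\tfrac32(\lambda\Re X-|X|^2)-(|m|-\Re m).
\]
\end{enumerate}
\end{lem}
\begin{proof}
Shift $\theta$ so that $f=\chi-\theta$ has mean zero. Set
\[
x=|X|,\quad y=\|f'\|\ge\|f\|,\quad \nu=\|u\|^2-2,\quad U^2=\sum_{n\ne1,2}|u_n|^2,\quad k=h-\tfrac32u .
\]
The first relation in (\ref{adm}) gives $|\chi'|\le L/2$, hence $L^2\ge4(1+y^2)$. It also gives the pointwise identities
\begin{equation}\label{pyth}
L^2=|k|^2+\tfrac34|u|^2+3\chi'^2,\qquad \tfrac92\chi'^2=L^2-|k|^2+\tfrac32\Re(u\bar k).
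\end{equation}
Averaging the first one,
\begin{equation}\label{L2}
L^2-A^2=\|k\|^2+\tfrac34\nu+3y^2 .
\end{equation}
We have $u_0=0$, and the second relation in (\ref{adm}) reads $\sum_{n\ne0}|u_n|^2/n=1$. Therefore
\begin{equation}\label{hur}
\nu=\sum_{n\neq0}\big(1-\tfrac2n\big)|u_n|^2\ge\tfrac13U^2-|u_1|^2,\qquad |u_2|\ge\sqrt2\,\big(1-|u_1|^2-\tfrac13U^2\big),
\end{equation}
where the last inequality uses $\sqrt s\ge s$ on $[0,1]$. Next, $\sum n(n-1)|\zeta_n|^2=\fint(\chi'^2-\chi')=y^2$ and $|\zeta_1-1|\le\|f\|^2/2$. Pairing $u$ with $\zeta-\zeta_0-e^{i\theta}$ gives
\begin{equation}\label{u1}
|u_1|\le x+\|u\|\big(\tfrac12y^2+\tfrac14y^4\big)^{1/2}.
\end{equation}

\noindent\textbf{Claim 1:} $\frac34\nu+3y^2\ge-x^2$.
\begin{proof}[Proof of Claim 1]
We may assume $\|u\|^2<2-4y^2$. Then (\ref{u1}) gives $|u_1|\le x+y$, and $3y^2-\frac34(x+y)^2+x^2=\frac14(x-3y)^2$.
\end{proof}

Since $I(\lambda,0)\ge L-\lambda\|k\|+\frac32\lambda\Re X$ and $L-\lambda\|k\|\ge\sqrt{1-\lambda^2}\sqrt{L^2-\|k\|^2}$, part a) follows from (\ref{L2}) and Claim 1.

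For b) put $v=\frac32\lambda\le\frac16$ and $I=I(\lambda,v)$. The right hand side of b) is less than $2.13$. From $|h|\ge2\chi'$ and $L\ge2$ we get
\[
I\ge(1-\lambda)\Big((1-v)L+2v\fint(1+\cos\chi)\chi'\Big)\ge\tfrac89\big(\tfrac56L+\tfrac13\big).
\]
So we may assume $2\le L\le\frac52$. Then
\[
y^2\le\tfrac9{16},\qquad 0.2325\le\kappa:=\frac L{L^2+9/2}\le\frac1{\sqrt{18}} .
\]

\noindent\textbf{Claim 2:} The left hand side of b) minus the right hand side is at least $E_0+\lambda^2E_1$, where
\[
E_0=0.162\,\nu+0.471\,y^2+1.296\,x^2,\qquad E_1=3.73\,|m|-2.4-0.4\,\nu-0.48\,y .
\]
\begin{proof}[Proof of Claim 2]
Let $c=\fint\cos\chi$. Since $\fint\chi'\cos\chi=0$, we have $|c|\le y$ and $\fint\chi'^2\cos\chi=\fint f'^2\cos\chi-c$. Multiplying the second identity in (\ref{pyth}) by $\cos\chi$ and averaging gives
\[
Lc=\kappa\fint\cos\chi\,\big(\tfrac92f'^2+|k|^2-\tfrac32\Re(u\bar k)\big).
\]
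Moreover $\fint u\bar\zeta\cos\chi=m$. Inserting $h=k+\frac32u$ in $I$, we obtain
\[
I\ge L+\tfrac32\lambda\Re X+\tfrac94\lambda^2\Re m-v\kappa\big(\|k\|^2+\tfrac92y^2\big)-\|k\|\,\|H\|,
\]
where $H=\lambda\zeta-v\cos\chi\,(\frac32\kappa u-\lambda\zeta)$. Expanding and using $\cos^2\chi\le1$,
\begin{align*}
\|H\|^2&\le\lambda^2-3\lambda v\kappa\Re m+2\lambda^2vc+v^2\big(\tfrac94\kappa^2\|u\|^2+3\kappa\lambda x+\lambda^2\big)\\
&\le\lambda^2\big(1.05+\tfrac9{32}\|u\|^2+\tfrac13y-\tfrac92\kappa\Re m\big).
\end{align*}
By Claim 1, $L^2-A^2+6x^2\ge0$. Since $4\le L+A\le1/0.216$, identity (\ref{L2}) yields
\[
L-A\ge0.216\big(\|k\|^2+\tfrac34\nu+3y^2+6x^2\big)-\tfrac32x^2 .
\]
We have $v\kappa\le0.0393$ and $(0.216-0.0393)\|k\|^2-\|k\|\|H\|\ge-1.42\|H\|^2$. Now add these inequalities. The total coefficient of $\Re m$ is $(2.25+6.39\kappa)\lambda^2$, which lies in $[3.73\lambda^2,1]$. So this term is at least $3.73\lambda^2|m|-(|m|-\Re m)$. Finally, $1.42(1.05+\frac9{32}\|u\|^2)+0.1\le2.4+0.4\nu$.
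\end{proof}

As $0\le\lambda^2\le1/81$, it remains to show that $E_0\ge0$ and $E_2\ge0$, where
\[
E_2:=81E_0+E_1\ge12.722\,\nu+38.15\,y^2+104\,x^2+3.73\,|m|-2.4-0.48\,y .
\]
Both are clear if $\nu\ge\frac15$. If $\nu<\frac15$, then (\ref{u1}) and $y^2\le\frac9{16}$ give $|u_1|\le x+1.19y$. Hence $\nu\ge-2x^2-2.84y^2$ and $E_0\ge0$.

The second Fourier coefficient of $\zeta^2$ has modulus at least $1-2y^2$, and $\|\zeta^2-e^{2i\theta}\|\le2y$. Since $|u_2|\le\frac32$, we get $2|m|\ge|u_2|-3y^2-2y(|u_1|+U)$. Together with (\ref{hur}) this gives
\[
E_2\ge(3.36U^2-3.73yU)+(0.237-0.48y)+32.55y^2+104x^2-15.4|u_1|^2-3.73y|u_1| .
\]
The two brackets are at least $-1.04y^2$ and $-0.25y^2$. Thus $E_2\ge88.6x^2-40.4xy+5y^2\ge0$.
\end{proof}

\subsection{Proof of Theorem \ref{free}}
For a Borel set $E\subset D^2$ put $M(E)=\|T\|(E\times\C)$ and $b(E)=\int_{E\times\C}\Omega\,d\|T\|$. By (\ref{pl}), $M(E)\ge|b(E)|$ and $M(E)\ge2|E|$. For an open disc $B=B(c,\rho)\subset D^2$ set
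\[
X(B)=\frac{b(B)}{2\pi\rho^2},\qquad m(B)=\frac1{2\pi\rho^3}\int_{B\times\C}(\bar z-\bar c)\,\Omega\,d\|T\| .
\]
Define
\[
\lambda(x)=\min\{10x,\tfrac19\},\qquad G(x)=A-2\int_0^x\lambda,\qquad \mathcal S(B)=\pi\rho^2\,G(|X(B)|).
\]
Then $G(x)+2x\lambda(x)=A+\frac1{10}\lambda(x)^2$, and $G<2$ on $[\frac59,\infty)$. As a function of $(\rho,b)$ with $\rho>0$, $\mathcal S$ is $C^1$, and it is $\frac19$-Lipschitz in $b$. Fix $\ep>0$. For open discs write $B'\prec B$ if
\[
B'\subset B\quad\text{and}\quad\mathcal S(B)-\mathcal S(B')\le(1+\ep)\,M(B\setminus B').
\]
This relation is reflexive and transitive.
\medskip

\noindent\textbf{Claim:} If $|X(B)|\le\frac59$, there is $B'\prec B$ of smaller radius.
\begin{proof}[Proof of the Claim]
Rotating $z$ about $c$ and rotating $w$, we may assume that $x=X(B)$ and $m(B)$ are real and nonnegative. Let $\lambda=\lambda(x)$. Let $v=\frac32\lambda$ if $x\le\frac19$ and $v=0$ otherwise. The discs $B_s=B(c_s,s)$ with $c_s=c+(s-\rho)v$ increase to $B$ as $s\uparrow\rho$. In particular $X(B_s)\to x$ and $m(B_s)\to m(B)$.

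Use the coordinates $z=c_s+se^{i\chi}$ and put $V=1+v\cos\chi$, $\zeta=e^{i\chi}$. Then $\Re(\bar\zeta\,dz)=V\,ds$, and
\begin{equation}\label{sl}
J_z=sV\,ds\wedge d\chi,\qquad \zeta\Omega+\bar\zeta\Omega'=-2iV\,ds\wedge dw .
\end{equation}
For almost every $s$, the slice $\partial(T\res(B_s\times\C))$ is a countable sum of closed Lipschitz curves $\gamma$, with additive mass \cite[4.2.25]{Fe}. At almost every point of these curves, $\tau$ is a positive multiple of $n\wedge\gamma'$ for a vector $n$ with $ds(n)=1$. Set
\[
u=-iw'/s,\qquad h=\zeta\,\Omega(n,\gamma')/(sV).
\]
By (\ref{pl}) and (\ref{sl}), $|n\wedge\gamma'|=sV|h|$ and $|h|^2=4\chi'^2+|2u-h|^2$. The last identity is the first relation in (\ref{adm}).

The total degree of $\zeta$ on the slice is one. The projection of the slice to the $w$-plane encloses the signed area $\int_{B_s\times\C}J_w=\int_{B_s\times\C}J_z=\pi s^2$. By the coarea formula $\int|h|$ is finite for almost every $s$. Lemma \ref{splice}, applied to $w/s$, therefore turns the slice into an admissible loop. By Stokes' theorem its moments are $X(B_s)$ and $m(B_s)$. Let $I_s$ be the value of $I(\lambda,v)$ on this loop. We claim that
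\begin{equation}\label{Is}
I_s\ge A+\tfrac1{10}\lambda^2-o(1)\qquad\text{as }s\uparrow\rho .
\end{equation}
If $x\le\frac19$, this follows from Lemma \ref{loop} b), because $\lambda\ge x$. If $\frac19<x\le\frac59$, then $\lambda=\frac19$ and it follows from Lemma \ref{loop} a). Indeed, the concave function $\sqrt{80/81}\sqrt{9/2-x^2}+x/6$ exceeds $2.123>A+\frac1{810}$ at both $\frac19$ and $\frac59$.

Since $1+\lambda\Re\Omega\ge0$, the coarea formula and (\ref{Is}) give
\[
M(B\setminus B_s)+\lambda\Re b(B\setminus B_s)\ge\int_s^\rho2\pi\sigma I_\sigma\,d\sigma\ge\big(A+\tfrac1{10}\lambda^2-o(1)\big)|B\setminus B_s| .
\]
On the other hand, differentiating $\mathcal S$ gives
\[
\mathcal S(B)-\mathcal S(B_s)=\big(G(x)+2x\lambda\big)|B\setminus B_s|-\lambda\Re b(B\setminus B_s)+o\big(M(B\setminus B_s)\big).
\]
Hence $B_s\prec B$ for $s$ close to $\rho$.
\end{proof}

Starting from $B^0=D^2$, choose $B^{n+1}\prec B^n$ with radius within $2^{-n}$ of the infimum of the possible radii. If the radii tend to zero, then $\limsup\mathcal S(B^n)\le0$, and so
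\begin{equation}\label{fin}
\mathcal S(D^2)\le(1+\ep)M(D^2).
\end{equation}
Otherwise the interior $B^\infty$ of $F=\bigcap B^n$ is a disc. The Lipschitz bound gives $\lim\mathcal S(B^n)\le\mathcal S(B^\infty)+\frac19M(F\setminus B^\infty)$, so $B^\infty\prec B^n$ for all $n$. By the choice of radii no smaller disc satisfies $B'\prec B^\infty$. The Claim then gives $|X(B^\infty)|>\frac59$. Thus $\mathcal S(B^\infty)\le2|B^\infty|\le M(B^\infty)$, and (\ref{fin}) holds again.

Since $T(\Omega)=0$, we have $\mathcal S(D^2)=\pi A$, and the inequality follows as $\ep\to0$. Finally, $C_1$ is the graph of $w=z^2/(\sqrt2|z|)$, on which $\Omega=A\frac z{|z|}J_z$. This gives the case of equality.\hfill$\Box$

\subsection{Proof of Theorem \ref{main} a)}
After a translation and a dilation, a competitor $T$ differs from $C_1$ by a cycle with compact support in $D^2\times\C$. Since $\Omega$ is exact, $T\res(D^2\times\C)$ satisfies the hypotheses of Theorem \ref{free}. Hence $\df(T)\le0$.\hfill$\Box$

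\section{Proof of Theorem \ref{main} b)}
The notation of Section III is no longer in use. We take $q$ large and set
\[
\ep=\frac1{p+q},\qquad S=\sqrt{1-\ep^2}=2\ep\mu,\qquad t_0=\frac1{40\ep},\qquad\delta=e^{-t_0/2}.
\]
The constants $c,C>0$ and those in $O(\cdot)$ are absolute, and $o(1)$ refers to $q\to\infty$. We write $f\lesssim f'$ for $f\le Cq^Cf'$. Any fixed positive power of $\delta$ absorbs such factors.

\subsection{An almost calibrating form}
A Lagrangian current gives no mass to the symplectic planes $\{z=0\}$ and $\{w=0\}$. Away from them write $z=r\cos\eta\,e^{i\chi_1}$, $w=r\sin\eta\,e^{i\chi_2}$, and set
\[
t=\log r,\quad Y=\cos2\eta,\quad y=Y-\ep,\quad\theta=\chi_2-\chi_1,\quad\xi=\tfrac12(\chi_1+\chi_2),\quad\alpha=Y\,d\xi-\tfrac12d\theta .
\]
The coframe $e^1=r\,dt$, $e^2=r\alpha$, $e^3=r\,d\eta$, $e^4=r\sin2\eta\,d\xi$ is orthonormal, and
\[
-\omega=\tfrac12d(r^2\alpha)=e^{12}-e^{34}.
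\]
The forms $N_1=e^{14}+e^{23}$, $N_2=e^{12}+e^{34}$, $N_3=e^{13}-e^{24}$ satisfy $\sum N_i^2=1$ on unit simple $2$-vectors. On $C_q$ we have $y=0$ and $e^{14}=1$. We measure the distance from these two conditions by
\[
\ex=y^2+2(1-e^{14}).
\]
All components of $\tau$ other than $e^{14}$ are bounded by $\sqrt\ex$.

Choose a smooth function $\lambda(t)$ with values in $[2,\frac52]$, constant for $t\ge1$, such that
\[
0\le\lambda'\le10\ep,\qquad\lambda'=10\ep\ \text{ on }[-t_0,0],\qquad|\lambda''|\le C\ep .
\]
Define
\begin{gather*}
h=\frac1S+\frac{\ep y}{S^3}+\ep(y^3-\lambda y^2),\qquad H=h+\tfrac12h_t,\qquad l=-\frac t\mu+\int_\ep^YH\,dY,\\
\psi=\frac{r^2}2\big((1-Y^2)h\,d\xi+l\,\alpha\big),\qquad\gamma=\frac{2\ep^2}{S^2}+S^3\ep\lambda .
\end{gather*}
The form $\psi$ is smooth on $\C^2\setminus\{0\}$. The term $-t/\mu$ in $l$ contributes $a\,\omega$ to $d\psi$, where $a$ is the potential of the Introduction. On Lagrangian planes $e^{12}=e^{34}=N_2/2$, and differentiation gives
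\begin{equation}\label{PQ}
d\psi=PN_1+QN_2,\qquad P=\sqrt{1-Y^2}\,H,\qquad Q=Yh-\tfrac12(1-Y^2)h_Y+\tfrac14l_t .
\end{equation}
The choice $h=1$, $l=Y+t_0/\mu$ gives a polynomial form $\psi_0$ with $d\psi_0=2J_z=\sqrt{1-Y^2}N_1+YN_2$ on Lagrangian planes. We interpolate between $\psi$ and $\psi_0$ on $-t_0-1\le t\le-t_0$, and use $\psi_0$ for smaller $t$. The resulting smooth form on $\C^2$ is still called $\psi$. For $t\ge-t_0$,
\begin{equation}\label{WR}
1-d\psi=\tfrac12(W+R),\qquad W=(N_1-P)^2+(N_2-Q)^2+N_3^2,\qquad R=1-P^2-Q^2 .
\end{equation}

\begin{lem}\label{cal}
The following hold on Lagrangian planes.
\begin{enumerate}
\item[a)] For $t\ge-t_0$ we have $P=1+O(y^2)$, $SQ=(1+\gamma)y+O(y^2)$ and
\[
S^2R=\Big(\gamma'-\gamma^2-\frac1{4\mu^2}\Big)y^2+O(|y|^3).
\]
\item[b)] $R\ge2\ep^2y^2$ for $-t_0\le t\le0$, and $R\ge-8\ep^2y^2$ for $t\ge0$.
\item[c)] $1\le4J_z+2W$ for $t\ge-t_0$, and $1-d\psi\ge-C\ep J_z$ for $t\le-t_0$.
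\end{enumerate}
\end{lem}
\begin{proof}
The first two terms of $h$ form the first order Taylor polynomial of $(1-Y^2)^{-1/2}$ at $Y=\ep$. Hence
\[
1-P^2=\Big(\frac{1+2\ep^2}{S^4}+2S\ep\lambda+S\ep\lambda'\Big)y^2+O(|y|^3).
\]
At $y=0$ we find $Q=0$ and $Q_Y=1/S+2\ep^2/S^3+S^2\ep\lambda$. As $\ep/S=1/(2\mu)$, this proves a).

The function $R$ is a polynomial in $y$ of bounded degree. Coefficientwise, $h$ and $H$ equal $1+\ep f+O(\ep^2)$ with $f=Y-\lambda Y^2+Y^3$, and $l_t=-2\ep+O(\ep^2)$. Therefore
\[
R=\ep\big(Y+Y(1-Y^2)f_Y-2f\big)+O(\ep^2)=\ep Y^4(2\lambda-3Y)+O(\ep^2),
\]
again coefficientwise. The coefficients of $1,y,y^2$ are given exactly by a). So
\[
R=\ep^2\big(\lambda'/\ep-\lambda^2-1+O(\ep)\big)y^2+\ep y^4(2\lambda-3y)+O(\ep^2|y|^3).
\]
Since $2\lambda-3y\ge\frac12$, the last two terms add up to at least $-C\ep^3y^2$. As $\lambda^2+1\le7.25$, b) follows.

Finally, $(P,Q)=(\sqrt{1-Y^2},Y)+O(\ep)$ gives $1-2J_z\le W+C\ep^2$, which implies the first part of c). For $t\le-t_0$ we have $d\psi\le2J_z+C_1\ep$ with an absolute constant $C_1$. Since $2J_z\le1$, this gives $1-d\psi\ge-4C_1\ep J_z$.
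\end{proof}

Let $\mathcal A_j=\{j\le t<j+1\}$.

\begin{lem}\label{tilt}
For every competitor $T$ and every $j\ge1-t_0$,
\[
\int_{\mathcal A_j}\ex\,d\|T\|\le C\int_{\mathcal A_{j-1}\cup\mathcal A_j\cup\mathcal A_{j+1}}(W+y^2)\,d\|T\| .
\]
\end{lem}
\begin{proof}
Write $1-e^{14}=(1-N_1)+e^{23}$. By Lemma \ref{cal} a),
\[
2(1-N_1)=(N_1-1)^2+N_2^2+N_3^2\le C(W+y^2).
\]
For a cut-off function $\varphi(t)$, on Lagrangian planes we have $d(\varphi r^2y\alpha)=2\varphi\sin2\eta\,e^{23}+\frac12\varphi'yN_2$, and this has integral zero on $T$. Since $|\sin2\eta-S|\le C|y|$,
\[
\int\varphi\,e^{23}\,d\|T\|\le C\int\big(|\varphi'||y||N_2|+\varphi|y|\sqrt\ex\big)\,d\|T\| .
\]
Young's inequality concludes the proof.
\end{proof}

\subsection{Passing to a smaller scale}
\begin{Prop}\label{step}
Let $q$ be large and let $T$ be a competitor with $\df(T)\ge0$ and
\begin{equation}\label{H}
\int_{\mathcal A_j}\ex\,d\|T\|\le\delta^2e^{j/100}\qquad\text{for all integers }j\ge-10 .
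\end{equation}
Then $\df(T)\le\delta^2$, and some translate of $T$, dilated by the factor $e$, satisfies (\ref{H}).
\end{Prop}
\begin{proof}
Let $dA=r^{-2}d\|T\|$ be the mass measure for the cylindrical metric $r^{-2}(|dz|^2+|dw|^2)$, and let $\delta_j=\delta e^{-199j/200}$. Then
\begin{equation}\label{H'}
\int_{\mathcal A_j}\ex\,dA\lesssim\delta_j^2\qquad(j\ge-5).
\end{equation}
Errors will be summed over the annuli by means of
\[
\sum_{j\ge0}e^j\delta_j^{31/30}\lesssim\delta^{31/30},\qquad\sum_{j\ge0}e^{2j}\delta_j^{61/30}\lesssim\delta^{61/30}.
\]
We write $\mathcal E$ for any nonnegative quantity $\lesssim\delta^{61/30}$.

Let $\pi=(t,\theta)$ and $Z_j=[j,j+1)\times S^1$. Let $\zeta(Y)$ be a cut-off function equal to $1$ for $|Y|\le\frac14$ and supported in $|Y|<\frac12$. We apply Lemma \ref{BV} to $\pi$ in the cylindrical metric. Put
\[
\Theta=p\chi_1-q\chi_2,\qquad\beta=\ep\,d\Theta=\alpha-y\,d\xi .
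\]
On $\{|Y|<\frac12\}$ the restrictions of $dy$ and $\beta$ to $\tau$ have cylindrical norm $O(\sqrt\ex)$. Also $2\ep\,d\xi=d\theta+2\beta$. Evaluating the coordinate forms on $r^2\tau$, we get on this set
\begin{equation}\label{jac}
dt\wedge d\theta=\frac1\mu+O(\sqrt\ex)
\end{equation}
and, up to errors $\lesssim\ex$,
\begin{equation}\label{lin}
N_2=-\frac1{2\ep}dy\wedge d\theta=2\,dt\wedge\beta+\frac y\ep\,dt\wedge d\theta,\qquad N_3=-\frac1{2S}dt\wedge dy-\mu\,\beta\wedge d\theta .
\end{equation}

Let $\mathcal N$ be the number of points of a fibre of $\pi$ that lie in the rectifiable set carrying $T$ and in $\{|Y|<\frac12\}$, counted with multiplicity. A point of this set in $\mathcal A_j$, $j\ge-5$, is \emph{good} if $\ex\le\delta_j^{1/2}$ and $\mathcal N\circ\pi=1$ there. Let $\mathcal G$ be the set of good points, $\mathcal B$ the set of all other points of $T$ in these annuli, and $K=\pi(\mathcal G)$.
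\medskip

\noindent\textbf{Claim 1:} (\ref{H'}) implies $\int_{\mathcal A_j}dA\lesssim1$ and $\int_{\mathcal A_j\cap\mathcal B}dA+|Z_j\setminus K|\lesssim\delta_j^{3/2}$.
\begin{proof}[Proof of Claim 1]
The variation of $[\zeta]$ on $Z_j$ is $\lesssim\delta_j^2$, and $[\zeta]=1$ for large $t$. Poincar\'e's inequality and summation from infinity give $\int_{Z_j}|[\zeta]-1|\lesssim\delta_j^2$. In particular $|Z_j\cap\{\mathcal N=0\}|\lesssim\delta_j^2$. By (\ref{jac}), $|dt\wedge d\theta|-\zeta\,dt\wedge d\theta\lesssim\ex$, so $\int_{Z_j}(\mathcal N-[\zeta])\lesssim\delta_j^2$. Hence $\int_{Z_j}|\mathcal N-1|\lesssim\delta_j^2$. By Chebyshev's inequality the set where $\ex>\delta_j^{1/2}$ has measure $\lesssim\delta_j^{3/2}$. On its complement the Jacobian of $\pi$ is at least $1/(2\mu)$, and the area formula gives the Claim.
\end{proof}

By Cauchy--Schwarz it follows that
\begin{equation}\label{bad1}
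\int_{\mathcal A_j}\sqrt\ex\,dA\lesssim\delta_j,\qquad\int_{\mathcal A_j\cap\mathcal B}\sqrt\ex\,dA\lesssim\delta_j^{7/4}.
\end{equation}
Fix a nonnegative smooth bump $\phi$ of integral one, rescaled to be supported in $(0,\log q)$. Thus $\int|\phi'|\le C/\log q$. Let
\[
m_\ell(T)=\frac1{2\pi}T\big(\phi(t)\,r\zeta y\,e^{-i\ell\theta}\,dt\wedge d\theta\big).
\]

\noindent\textbf{Claim 2:} After a translation of $T$, (\ref{H'}) still holds and $|m_p|+|m_q|\lesssim\delta^2$.
\begin{proof}[Proof of Claim 2]
By (\ref{bad1}), $|m_p|+|m_q|\lesssim\delta$. The derivative of $y$ in the direction $b=(b_1,b_2)\in\C^2$ is given by
\begin{equation}\label{tr}
r\,\partial_by=2\sin2\eta\,\Re\big(\sin\eta\,\bar b_1e^{i(q\theta+\Theta)}-\cos\eta\,\bar b_2e^{i(p\theta+\Theta)}\big).
\end{equation}
On $0<t<\log q$ the function $[\zeta e^{i\Theta}]$ has variation $\lesssim\delta$, and it has modulus one on $K$. So its $L^1$ distance from some constant $e^{i\Theta_0}$ is $\lesssim\delta$. When we differentiate the form defining $m_\ell$ in the direction $b$, every term other than the one containing (\ref{tr}) keeps a factor $y$. Let $\eta_0$ be the value of $\eta$ on $C_q$. Translation by $b$ then changes $m_q$ by $S\sin\eta_0\,e^{i\Theta_0}\bar b_1$ and $m_p$ by $-S\cos\eta_0\,e^{i\Theta_0}\bar b_2$, up to errors $\lesssim\delta|b|+|b|^2$. Choose $b$, with $|b|\lesssim\delta$, so that these linear terms cancel $m_q$ and $m_p$. At corresponding points the new $\ex$ is at most $C(\ex+|b|^2/r^2)$. So (\ref{H'}) follows from (\ref{H}) and the area bound of Claim 1, whose proof applies to the original current for $j\ge-9$.
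\end{proof}

From now on $T$ is this translate, and $\mathcal G,\mathcal B,K$ refer to it. Identify $\mathcal G$ with $K$, and define functions on the cylinder, equal to zero outside $K$, by
\[
u=ry,\qquad A=rS(N_2-Q),\qquad B=rSN_3,\qquad v=-A-\gamma u .
\]
Let $U(t,\theta)=\int\phi(s)u(t+s,\theta)\,ds$. Subscripts $\ell$ denote Fourier coefficients in $\theta$, $\Pi$ is the projection onto the modes $|\ell|\notin\{p,q\}$, and $\|\cdot\|$ is the norm of $L^2((0,\infty)\times S^1)$.

For large $t$ the current $T$ is a translated cone. By (\ref{tr}), $u$ converges exponentially fast to a function $u_\infty(\theta)$ with $\Pi u_\infty=0$. The function $r\Theta$ behaves in the same way. So by (\ref{lin}) the functions $v$, $\Pi u$ and $\Pi B$ decay exponentially.
\medskip

\noindent\textbf{Claim 3:} Up to derivatives of order at most two of measures of mass $\lesssim e^j\delta_j^{7/4}$ on $Z_j$,
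\begin{equation}\label{eqs}
\partial_tu=v,\qquad\partial_tv-u-\frac1{\mu^2}\partial_\theta^2u=\frac2\mu\partial_\theta B .
\end{equation}
The modes $|\ell|>\delta_j^{-1/5}$ of $u$ have norm $\lesssim e^j\delta_j^{31/30}$ in $L^2(Z_j)$, and
\begin{equation}\label{poi}
\|u-U\|+\|\partial_tU\|\le C(\log q)^2\|v\|+\mathcal E^{1/2}.
\end{equation}
\begin{proof}[Proof of Claim 3]
On the tangent planes at good points write $dy=y_1dt+y_2d\theta$ and $\beta=\beta_1dt+\beta_2d\theta$. Extend these coefficients and $y$ by zero outside $K$. Test $\partial T=0$ with $\varphi\zeta y\,d\theta$, $\varphi\zeta y\,dt$ and $\varphi\zeta\beta$, where $\varphi=\varphi(t,\theta)$. This gives
\[
\partial_ty=y_1,\qquad\partial_\theta y=y_2,\qquad\partial_t\beta_2=\partial_\theta\beta_1 ,
\]
up to the contributions of $\mathcal B$. By (\ref{bad1}) these are derivatives of order at most one of measures of mass $\lesssim\delta_j^{7/4}$. By (\ref{jac}), (\ref{lin}) and Lemma \ref{cal} a), up to errors $\lesssim\ex$,
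\[
\frac{u-v}r=SN_2=-y_1=2y+4\ep\beta_2,\qquad\frac B{rS}=N_3=-\frac\ep{S^2}y_2-\beta_1 .
\]
Eliminating $y_i$ and $\beta_i$ gives (\ref{eqs}).

The function $[\zeta y^2]$ equals $y^2$ on $K$ and has $BV$ norm $\lesssim\delta_j^2$ on $Z_j$. Since $BV\subset L^2$, we get $\|u\|_{L^4(Z_j)}\lesssim e^j\delta_j$. The function $[\zeta y]$ has $BV$ norm $\lesssim\delta_j$, and its $L^1$ distance from $u/r$ is $\lesssim\delta_j^{7/4}$. Let $u^*$ be a mollification of $u$ at scale $\delta_j^{1/10}$ which uses only larger values of $t$. Then $\|u-u^*\|_{L^1(Z_j)}\lesssim e^j\delta_j^{11/10}$, and interpolation with the $L^4$ bound gives
\[
\|u-u^*\|_{L^2(Z_j)}\lesssim e^j\delta_j^{31/30}.
\]
Since $\|\partial_\theta u^*\|_{L^2(Z_j)}\lesssim e^j\delta_j^{9/10}$, the assertion on the high modes follows.

The same estimates hold on $Z_j'=[j,j+2+\log q]\times S^1$, and there $|\partial_tu^*-v^*|\lesssim e^j\delta_j^{7/4-4/10}$ by (\ref{eqs}). So for $0\le s\le\log q$,
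\[
\|u(\cdot+s,\cdot)-u\|_{L^2(Z_j)}\le s\|v\|_{L^2(Z_j')}+Cq^Ce^j\delta_j^{31/30}.
\]
Sum the squares over $j$, and integrate in $s$ against $\phi$ and $|\phi'|$, recalling that $\int\phi'=0$. This gives (\ref{poi}).
\end{proof}

Let $\gamma_\infty$ be the value of $\gamma$ for $t\ge1$, and let $\Gamma=\gamma_\infty\int_0^{2\pi}u_\infty^2\,d\theta$.
\medskip

\noindent\textbf{Claim 4:} There is a number $\mathcal Q\ge0$ such that
\begin{gather}
\int_0^\infty\!\!\int_0^{2\pi}\Big(A^2+B^2-\Big(\gamma^2+\frac1{4\mu^2}\Big)u^2\Big)d\theta\,dt\ge\Gamma+c\mathcal Q-\mathcal E,\label{quad}\\
\int_{Z_j}(u^2+A^2+B^2)\lesssim(1+j)(\mathcal Q+\mathcal E)\qquad(j\ge0).\label{grow}
\end{gather}
\begin{proof}[Proof of Claim 4]
Up to the errors of Claim 3, the second equation in (\ref{eqs}) reads
\begin{equation}\label{mode}
v_\ell'+k_\ell u_\ell=\frac{2i\ell}\mu B_\ell,\qquad k_\ell=\frac{\ell^2-pq}{pq}.
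\end{equation}
Consider first $|\ell|\notin\{p,q\}$. There is no integer between $q$ and $p$, and this is where the degree of the vortex enters. It gives $|\ell^2-pq|\ge(3-o(1))|\ell|$ and $|k_\ell|\ge\ep$. For $t\in[j,j+1)$ and $|\ell|\le\delta_j^{-1/5}$, test (\ref{mode}) with $\phi(\cdot-t)$ and divide by $k_\ell$. The errors have $\ell^2$ norm $\lesssim e^j\delta_j^{5/4}$, and the higher modes are controlled by Claim 3. By Young's inequality for convolutions,
\[
3\ep\|\Pi U\|\le(1+o(1))\|\Pi B\|+\frac C{\log q}\|v\|+\mathcal E^{1/2}.
\]
With (\ref{poi}) this gives $8.9\,\ep^2\|\Pi u\|^2\le\|\Pi B\|^2+o(1)\|v\|^2+\mathcal E$. On the other hand $\gamma^2+1/(4\mu^2)\le7.3\,\ep^2$ and $\|\Pi v\|\le\|\Pi A\|+3\ep\|\Pi u\|$. So these modes contribute to (\ref{quad}) at least
\[
c\big(\|\Pi v\|^2+\|\Pi B\|^2+\ep^2\|\Pi u\|^2\big)-o(1)\|v\|^2-\mathcal E .
\]

Now let $|\ell|\in\{p,q\}$, so that $|k_\ell|=|\ell|/\mu^2$. Put
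\[
F_\ell=\frac{i\ell}{\mu^2k_\ell}B_\ell-\frac{u_\ell}{2\mu}.
\]
Then (\ref{mode}) says that $F_\ell=v_\ell'/(2\mu k_\ell)$, where $|2\mu k_\ell|\ge1$. In particular $F_\ell$ decays exponentially. The contribution of this mode to (\ref{quad}) is
\begin{equation}\label{crit}
2\pi\int_0^\infty\Big(|v_\ell|^2+|F_\ell|^2+2\gamma\Re(v_\ell\bar u_\ell)+\frac1\mu\Re(F_\ell\bar u_\ell)\Big)dt .
\end{equation}
By Claim 2 and (\ref{bad1}), $|U_\ell(0)|\lesssim\delta^{7/4}$. Let $V$ be $U_\ell$ times a cut-off function which vanishes for $t\le1$ and equals $1$ for $t\ge2$. By (\ref{poi}),
\[
\|u_\ell-V\|+\|V'\|\le C(\log q)^2\|v\|+\mathcal E^{1/2}.
\]
Test the first equation in (\ref{eqs}) and equation (\ref{mode}) with $\bar V$, whose $C^2$ norm on $[j,j+1]$ is $\lesssim e^j\delta_j$. Up to errors bounded by $\mathcal E$,
\[
2\Re\int v_\ell\bar V=|(u_\infty)_\ell|^2-2\Re\int(u_\ell-V)\bar V',\qquad\int F_\ell\bar V=-\frac1{2\mu k_\ell}\int v_\ell\bar V'.
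\]
Replace $\bar u_\ell$ by $\bar V$ in (\ref{crit}). Since $\gamma$ and $1/\mu$ are $O(\ep)$, we find that (\ref{crit}) is at least
\[
2\pi\gamma_\infty|(u_\infty)_\ell|^2+\|v_\ell\|^2+\tfrac12\|F_\ell\|^2-o(1)\|v\|^2-\mathcal E .
\]
Adding all the modes proves (\ref{quad}) with
\[
\mathcal Q=\|v\|^2+\|\Pi B\|^2+\ep^2\|\Pi u\|^2+\sum_{|\ell|\in\{p,q\}}\|F_\ell\|^2 .
\]
Estimate (\ref{grow}) follows from $|V(t)|^2\le t\|V'\|^2$.
\end{proof}

\noindent\textbf{Claim 5:} $\displaystyle\int_{\mathcal B\cap\{t\ge0\}}y^2\,d\|T\|\le3\int_{\mathcal B\cap\{t\ge-1\}}W\,d\|T\|+\mathcal E$.
\begin{proof}[Proof of Claim 5]
By Lemma \ref{cal} c), $y^2\le4y^2J_z+3W$. Let $\varphi_j(t)$, $j\in\mathbb Z$, be a partition of unity by translates of a function supported in $(-1,1)$. For $j\ge0$ let $f_j$ be the density of $z_\#(T\res\varphi_jy^2)$. By Lemma \ref{BV}, now in the Euclidean metric, and Sobolev's inequality, $\|f_j\|_{L^2(\C)}\lesssim e^j\delta_j^2$. By Claim 1 the set $E=z(\mathcal B\cap\operatorname{spt}\varphi_j)$ has area $\lesssim e^{2j}\delta_j^{3/2}$. Since $J_z>0$ at good points,
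\[
\int_{\mathcal B}\varphi_jy^2J_z\,d\|T\|\le\int_Ef_j\lesssim e^{2j}\delta_j^{11/4}.
\]
Sum over $j\ge0$.
\end{proof}

We now integrate $1-d\psi$ over $T$. By Stokes' theorem and Lemma \ref{flux},
\begin{equation}\label{tot}
\lim_{\rho\to\infty}\int_{B_\rho}(1-d\psi)\,d\|T\|=\frac\mu{2S^2}\Gamma-\df(T).
\end{equation}
We bound the left hand side from below on four regions.
\begin{itemize}
\item On $\mathcal G\cap\{t\ge0\}$ use (\ref{WR}), Lemma \ref{cal} a), (\ref{jac}) and $\gamma'\ge0$. The integral is at least $\mu/(2S^2)$ times the left hand side of (\ref{quad}), up to errors $\lesssim e^{2j}\delta_j^{9/4}$ on $\mathcal A_j$.
\item On $\mathcal B\cap\{t\ge0\}$ the integrand is at least $\frac12W-4\ep^2y^2$, and Claim 5 applies.
\item On $\{-t_0\le t<0\}$ the integrand is at least $\frac12W+\ep^2y^2$.
\item On the ball $\{r<\delta^2\}$ the integrand is at least $-C\ep J_z$. The integral of $J_z$ over the cylinder $\{|z|<\delta^2\}$ is $q\pi\delta^4$, and $-J_z\le W/2$ outside the ball. So this region contributes at least $-C\delta^4-C\ep\int_{\{|z|<\delta^2\le r\}}W\,d\|T\|$. The last set contains no good points.
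\end{itemize}
The terms containing $\Gamma$ cancel in (\ref{tot}), and the small multiples of $W$ are absorbed. We are left with
\[
\df(T)+\mathcal Q+\int_{\{-t_0\le t<0\}\cup\mathcal B}(W+y^2)\,d\|T\|\lesssim\delta^{61/30}.
\]
In particular $\df(T)\le\delta^2$. On $\mathcal G$ we have $W=(A^2+B^2)/(rS)^2+O(\ex^2)$. So (\ref{grow}) and Lemma \ref{tilt} give
\[
\int_{\mathcal A_j}\ex\,d\|T\|\lesssim(1+|j|)\,\delta^{61/30}\qquad(j\ge-11).
\]
For $q$ large this implies $\int_{\mathcal A_j}\ex\,d\|T\|\le e^{-2}\delta^2e^{(j+1)/100}$, which is (\ref{H}) for the dilated current.
\end{proof}

\subsection{Proof of Theorem \ref{main} b)}
Suppose that a competitor has positive deficit. Translate it so that it agrees with $C_q$ at infinity. As in \cite{GLO}, shrink it so that it agrees with $C_q$ outside a small ball; then (\ref{H}) holds trivially. Now apply Proposition \ref{step} repeatedly. Each step multiplies the deficit by $e^2$, while the deficit never exceeds $\delta^2$. This is a contradiction.\hfill$\Box$

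\section{Applications}
\subsection{Legendrian currents in the Heisenberg group}
Let $\mathbb H^2=\C^2\times\R$ carry the contact form $d\varphi+\frac12r^2\alpha$ and the horizontal metric pulled back from $\C^2$. Orriols \cite{Or} proved existence and partial regularity of mass-minimizing Legendrian currents. He conjectured that in dimension two their singularities are branch points and Schoen--Wolfson cones. The second type does occur.

\begin{Co}
For $q=1$ and for $q\ge q_0$, the cone $C_q\times\{0\}$ is a locally mass-minimizing Legendrian current in $\mathbb H^2$. Its multiples $k(C_q\times\{0\})$, $k\ge2$, are not.
\end{Co}
\begin{proof}
The lift is Legendrian because $\alpha$ vanishes on $C_q$. Projection to $\C^2$ sends Legendrian integral currents to Lagrangian ones and does not increase mass, so Theorem \ref{main} applies. The Hamiltonian variations which decrease the area of a multiple cover (Remark \ref{nocal}) lift to compactly supported Legendrian variations.
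\end{proof}

\subsection{Area-preserving maps of the disc}
The double-covering map $w_0=z^2/(\sqrt2|z|)$ is a singular equilibrium in incompressible elasticity. Its minimality was studied by Bevan \cite{Be}, following a question of Ball.

\begin{Co}
Let $w\in W^{1,2}\cap L^\infty(D^2,\C)$ satisfy $\det\nabla w=1$ a.e. and $\int_{D^2}\partial_zw=0$. Then
\[
\int_{D^2}\sqrt{2+|\nabla w|^2}\ge\frac{3\pi}{\sqrt2},\qquad\int_{D^2}|\nabla w|^2\ge\frac{5\pi}2,
\]
with equality for $w_0$.
\end{Co}
\begin{proof}
The graph of $w$ is a Lagrangian current with area element $\sqrt{2+|\nabla w|^2}$, on which $\Omega=2\partial_zw\,J_z$. It has no boundary in $D^2\times\C$, because smooth maps are dense in $W^{1,2}$. Apply Theorem \ref{free}, and then the Cauchy--Schwarz inequality.
\end{proof}

When $w=w_0$ on $\partial D^2$, the conclusion also follows from \cite{GLO}. Here only one Fourier coefficient of the trace is prescribed.

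\section{Appendix: two auxiliary results}
\begin{lem}\label{splice}
Let $(e^{i\chi_j},w_j)$ be countably many closed Lipschitz curves in $S^1\times\C$. Let $h_j$ be measurable, nonzero a.e., and satisfy the first relation in (\ref{adm}), with $\sum_j\int|h_j|<\infty$. Assume that the degrees of the $e^{i\chi_j}$ add up to $1$ and that the signed areas enclosed by the $w_j$ add up to $\pi$. Then there is an admissible loop for which $2\pi X$, $2\pi m$ and $2\pi I(\lambda,v)$ are the sums of the corresponding integrals over the curves.
\end{lem}
\begin{proof}
Let $h_j$ transform like a derivative under changes of parameter. Then the hypotheses and the integrals are invariant under reparametrization and under translation of each $w_j$. Parametrize all the curves with the same constant value of $|h_j|$, so that the lengths of the parameter intervals add up to $2\pi$. By (\ref{adm}), $|w_j'|$ and $|\chi_j'|$ are bounded by this constant.

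Some curve has nonzero degree, so it meets every value of $e^{i\chi}$. Translate each of the other curves in $w$ so that it starts on this curve, and insert its parameter interval at that point. Define $\chi$ and $w$ by integrating the rearranged derivatives. An inserted interval changes $w$ by $0$ and $\chi$ by a multiple of $2\pi$. Hence $e^{i\chi}$ keeps its original values on every piece, and all the integrals, including the enclosed area, add up.
\end{proof}

\begin{lem}\label{flux}
In the notation of Section IV, let $C'=C_q+b$ and let $u_\infty(\theta)$ be the limit of $ry$ along $C'$. Then
\[
\lim_{\rho\to\infty}\Big(\M(C'\res B_\rho)-\int_{\partial(C'\res B_\rho)}\psi\Big)=\frac{\mu\gamma_\infty}{2S^2}\int_0^{2\pi}u_\infty^2\,d\theta .
\]
\end{lem}
\begin{proof}
In this proof $q$ and $b$ are fixed, and errors refer to $\rho\to\infty$. Let $b^i(\theta)=e^i(b)$ along the link of $C_q$. Then $u_\infty=-2Sb^3$ and $\fint b^1=0$. The forms $e^1,e^3$ span the radial directions of the two coordinate planes, so $\fint((b^1)^2+(b^3)^2)=|b|^2/2$. The ray of $C'$ with angle $\theta$ leaves $B_\rho$ at distance $-b^1+(\rho^2-|b|^2+(b^1)^2)^{1/2}$ from the vertex. Hence
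\[
\M(C'\res B_\rho)=\pi\mu\Big(\rho^2-|b|^2+2\fint(b^1)^2\Big)+o(1)=\pi\mu\rho^2-\frac\mu{4S^2}\int_0^{2\pi}u_\infty^2\,d\theta+o(1).
\]
On the boundary curve $\oint d\xi=2\pi\mu/S$ and $\oint\beta=0$. Also $\oint\alpha=0$, because $C'$ is Lagrangian. Therefore $\oint y\,d\xi=0$. The relation $2\,dt\wedge\alpha=-dy\wedge d\xi$ and the expansion $y=u_\infty/r+O(r^{-2})$ give $\alpha=(\frac12y+O(\rho^{-2}))\,d\xi$ on this curve. By (\ref{PQ}) and Lemma \ref{cal} a), on $\partial B_\rho$,
\[
(1-Y^2)h=S+c_1y-\frac{1+\gamma_\infty}Sy^2+O(|y|^3),\qquad l=c_2+\frac yS+O(y^2),
\]
where $c_1,c_2$ are constant on $\partial B_\rho$. It follows that
\[
\oint\psi=\pi\mu\rho^2-\frac\mu{2S^2}\Big(\frac12+\gamma_\infty\Big)\int_0^{2\pi}u_\infty^2\,d\theta+o(1).
\]
Subtracting proves the lemma.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Be} J. Bevan, On double-covering stationary points of a constrained Dirichlet problem, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 31 (2014), 391--411.
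\bibitem{DS} C. De Lellis, E. Spadaro, Regularity of area minimizing currents I: gradient $L^p$ estimates, Geom. Funct. Anal. 24 (2014), 1831--1884.
\bibitem{Fe} H. Federer, Geometric Measure Theory, Springer, 1969.
\bibitem{GLO} F. Gaia, X. Li, G. Orriols, All stable Schoen--Wolfson cones are minimizing, arXiv:2611.27966.
\bibitem{GOR} F. Gaia, G. Orriols, T. Rivi\`ere, A variational construction of Hamiltonian stationary surfaces with isolated Schoen--Wolfson conical singularities, arXiv:2311.15734.
\bibitem{GR} F. Gaia, T. Rivi\`ere, A variational approach to $S^1$-harmonic maps and applications, arXiv preprint, November 2021.
\bibitem{Hu} A. Hurwitz, Sur quelques applications g\'eom\'etriques des s\'eries de Fourier, Ann. Sci. \'Ecole Norm. Sup. 19 (1902), 357--408.
\bibitem{JS} R. Jerrard, H. M. Soner, Functions of bounded higher variation, Indiana Univ. Math. J. 51 (2002), 645--677.
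\bibitem{La} G. Lawlor, A sufficient criterion for a cone to be area-minimizing, Mem. Amer. Math. Soc. 91 (1991), no. 446.
\bibitem{LW} Y.-I. Lee, M.-T. Wang, Hamiltonian stationary shrinkers and expanders for Lagrangian mean curvature flows, arXiv:0707.0239.
\bibitem{Or} G. Orriols, Existence and partial regularity of Legendrian area-minimizing currents, arXiv:2406.09378.
\bibitem{SW} R. Schoen, J. Wolfson, Minimizing area among Lagrangian surfaces: the mapping problem, J. Differential Geom. 58 (2001), 1--86.
\bibitem{Wo} J. Wolfson, Lagrangian homology classes without regular minimizers, J. Differential Geom. 71 (2005), 307--313.
\end{thebibliography}
\end{document}
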